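\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{claim}{Claim}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\KL}{\operatorname{KL}}

\title[Uniqueness of Busemann functions]{Uniqueness of Busemann limits in first-passage percolation and segregation of competing species in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider i.i.d.\ first-passage percolation on $\Z^d$, $d\ge2$, with a log-concave edge-weight density, such as the exponential one. We show that each supporting hyperplane of the limit shape determines a single limiting Busemann function and a single limiting family of geodesics: all sequences of targets that have the right slope in mean give the same limit in probability, and this limit is a function of the weights. The proof uses neither planarity nor any hypothesis on curvature or fluctuations. It follows that the rescaled colonies of the multi-type Richardson model converge to a random partition of $\R^d$ into cones.
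\end{abstract}

\maketitle

\section{Introduction}

In this paper $d\ge 2$, and $\mu$ is a probability measure on $[0,\infty)$ with a log-concave density $f$. The exponential and uniform distributions are examples. The nearest-neighbor edges of $\Z^d$ carry independent weights $\tau_e$ with law $\mu$, and the \emph{passage time} $\tau(\gamma)$ of a path is the sum of the weights of its edges. For a site $x$ and a nonempty set $A\subseteq\Z^d$, let $\tau(x,A)$ be the least passage time of a path from $x$ to $A$. Almost surely it is attained by a unique path, the \emph{geodesic} $\Gamma(x,A)$. We identify a site with the corresponding singleton, and write $\Lambda_r=[-r,r]^d\cap\Z^d$.

To first order, the random metric $\tau$ is deterministic.

\begin{theorem}[Cox and Durrett \cite{CD}, Kesten \cite{K86}]\label{thm:shape}
There is a norm $g$ on $\R^d$ such that $(\tau(0,x)-g(x))/|x|\to0$ as $|x|\to\infty$, almost surely and in $L^1$.
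\end{theorem}

The unit ball $B_\mu$ of $g$ is the \emph{limit shape}. Finer information, such as the route taken by a geodesic or the outcome of a race between two sites, is contained in the \emph{Busemann functions}
\[
B_A(x,y)=\tau(x,A)-\tau(y,A).
\]
A basic prediction, which goes back to Newman \cite{N}, is that $B_A(x,y)$ and $\Gamma(x,A)$ converge as the target $A$ recedes in a given direction, and that the limits retain nothing about $A$ except that direction.

In the plane this is well understood. It was proved for almost every direction under a curvature hypothesis on $B_\mu$ in \cite{N,LN}. Following Hoffman's use of Busemann functions \cite{H}, the hypothesis was weakened to differentiability by Damron and Hanson \cite{DH14,DH17}, and a general theory was built by Ahlberg and Hoffman \cite{AH}. Differentiability for planar Gamma weights has since been announced in \cite{O}. The uniqueness proofs in these papers depend on the fact that planar geodesics are ordered. For $d\ge3$ one can still average over targets and extract subsequential weak limits on an enlarged probability space \cite{ADH,BDH}. But as far as we know it has been open, for every continuous $\mu$, whether these limits depend on the subsequence or on the targets, and whether they are determined by the weights. Uniqueness is left open even in Alexander's work \cite{A20}, which assumes both curvature bounds and a positive fluctuation exponent.

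Our purpose is to prove uniqueness in all dimensions. Call a linear functional $\rho$ \emph{supporting} if its maximum on $B_\mu$ is $1$. A \emph{$\rho$-sequence} is a sequence of nonempty sets $A_n\subseteq\Z^d$, possibly random but independent of the weights, whose distance from the origin tends to infinity in probability, and such that
\begin{equation}\label{eq:rhoseq}
\E B_{A_n}(0,y)\to\rho(y)\qquad\text{for every }y\in\Z^d.
\end{equation}
For example, if $\rho$ is supporting and $\alpha_n$ is uniform on $[0,n]$, then the half-spaces $\{\rho\ge\alpha_n\}$ form a $\rho$-sequence (see Section~\ref{sec:background}). This is the averaging used in \cite{DH14,BDH}. Convergence of paths will mean convergence of their first $k$ steps for every $k$.

\begin{theorem}\label{thm:main}
Let $\rho$ be supporting. There are random variables $B^\rho(x,y)$ and infinite geodesics $\Gamma^\rho_x$ starting at $x$, all of them translation-covariant measurable functions of the weights, such that for every $\rho$-sequence $(A_n)$ and all $x,y\in\Z^d$,
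\[
B_{A_n}(x,y)\to B^\rho(x,y)\quad\text{and}\quad\Gamma(x,A_n)\to\Gamma_x^\rho\qquad\text{in probability.}
\]
Almost surely any two of the geodesics $\Gamma^\rho_x$ coalesce, and $\rho(z)/g(z)\to1$ as $z\to\infty$ along each of them.
\end{theorem}

For point-to-point geodesics this has the following consequence. A set $\mathcal T\subseteq\Z^d$ has \emph{density one} if $|\mathcal T\cap\Lambda_n|/|\Lambda_n|\to1$.

\begin{theorem}\label{thm:points}
The norm $g$ is continuously differentiable away from $0$, and there is a deterministic set $\mathcal T\subseteq\Z^d$ of density one with the following property. If $z_n\in\mathcal T$, $|z_n|\to\infty$ and $z_n/|z_n|\to u$, then for $\rho=\nabla g(u)$ and all $x,y\in\Z^d$,
\[
\tau(x,z_n)-\tau(y,z_n)\to B^\rho(x,y)\quad\text{and}\quad\Gamma(x,z_n)\to\Gamma^\rho_x\qquad\text{in probability.}
\]
\end{theorem}

The strongest form of the prediction asks for almost sure convergence with $\mathcal T=\Z^d$. We do not prove this, nor do we exclude other infinite geodesics with the same direction as $\Gamma_x^\rho$ that do not arise from $\rho$-sequences.

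We turn to the Richardson model. Species $1,\dots,k$ start from distinct sites $x_1,\dots,x_k$, and species $i$ colonizes
\[
C_i=\{z\in\Z^d:\tau(x_i,z)<\tau(x_j,z)\text{ for all }j\ne i\}.
\]
Several colonies can be infinite at once \cite{HP,GM,H}. Damron and Hochman \cite{DHo} constructed planar distributions with atoms for which infinitely many species coexist and the union of the geodesics from the origin has infinitely many ends; see also \cite{AD}. It is then natural to ask how coexisting species share space. In the plane they are separated by interfaces, which were studied in \cite{P}. In general dimension, Gou\'er\'e \cite{G} showed that the colonies resemble Voronoi cells with high probability when the initial sites are far apart. For fixed initial sites and $d\ge3$, however, topology does not prevent two colonies from being interwoven, each filling a positive fraction of every macroscopic part of some cone. We show that this does not happen. By a cone we mean a measurable set, possibly empty, that is invariant under positive dilations.

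\begin{theorem}\label{thm:cones}
For any distinct $x_1,\dots,x_k$ there is a random partition of $\R^d\setminus\{0\}$ into cones $\mathcal K_1,\dots,\mathcal K_k$ such that, for each $i$, the volume of
\[
\bigl(\{u\in\R^d:\lfloor nu\rfloor\in C_i\}\,\triangle\,\mathcal K_i\bigr)\cap[-1,1]^d
\]
tends to $0$ in probability as $n\to\infty$.
\end{theorem}

Since $g$ is differentiable, distinct supporting functionals touch $B_\mu$ in disjoint sets, and so they give distinct geodesics $\Gamma_0^\rho$. Thus the tree of geodesics from the origin has infinitely many ends for our distributions too.

The idea of the proof of Theorem~\ref{thm:main} is to let two species race to two different targets, and to speed up just one of the species so much that it wins both races. If this can be done at arbitrarily large scales for a bounded cost in entropy, then a zero--one argument shows that the two races have the same winner with probability tending to one. The required gain is measured by
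\[
Z(x,y)=\tau(x,y)-\rho(y-x),\qquad \psi(y)=\E\,[Z(0,y)_+],
\]
and is supplied by the next theorem.

\begin{theorem}\label{thm:tail}
Let $\rho$ be supporting. There are $y_k\in\Z^d$ with $\psi(y_k)\to\infty$ such that, for every $K>0$,
\[
\liminf_{k\to\infty}\PP\bigl(Z(0,y_k)\le-K\psi(y_k)\bigr)>0.
\]
\end{theorem}

In particular, along this sequence the nonrandom fluctuation $\E\tau(0,y)-g(y)$ is at most a constant times the standard deviation of $\tau(0,y)$. Comparisons of this type obtained by the method of \cite{A97} lose a logarithmic factor, which our zero--one argument cannot afford. To find scales at which nothing is lost we need $\psi$ to grow at least polynomially.

\begin{theorem}\label{thm:power}
There is $\eta>0$ such that $\inf_{s\in\R}\E|\tau(0,y)-s|\ge|y|^\eta$ whenever $|y|$ is large.
\end{theorem}

See \cite{NP} and \cite[Chapter 3]{ADH} for earlier lower bounds on fluctuations. Here Theorem~\ref{thm:power} is only a tool, and coalescence and differentiability are by-products; our subject is uniqueness. We prove the theorems in the order stated. Section~\ref{sec:main} uses Theorem~\ref{thm:tail}, whose proof in Section~\ref{sec:tail} uses Theorem~\ref{thm:power}. Sections~\ref{sec:tail} and~\ref{sec:power} do not depend on Sections~\ref{sec:main} and~\ref{sec:points}.

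\section{Background on passage times and log-concave weights}\label{sec:background}

Constants $c,C$ depend only on $d$ and $\mu$ unless we say otherwise. The density $f$ is bounded and $\mu$ has an exponential moment. Since $\mu(\{0\})=0$, counting paths gives $c_0>0$ such that
\begin{equation}\label{eq:peierls}
\PP(\text{some self-avoiding path of $k$ edges from $0$ has passage time}<c_0k)\le e^{-k}.
\end{equation}
In particular, balls of the metric $\tau$ are finite. We need one quantitative form of Theorem~\ref{thm:shape}.

\begin{theorem}[Kesten \cite{K93}, Alexander \cite{A97}]\label{thm:rate}
For $x\in\Z^d$ with $|x|\ge2$,
\[
\operatorname{Var}\tau(0,x)\le C|x|,\qquad g(x)\le\E\tau(0,x)\le g(x)+C|x|^{1/2}\log|x|.
\]
\end{theorem}

Let $\rho$ be supporting and put $m(\alpha)=\E\tau(0,\{\rho\ge\alpha\})$. Then $m(\alpha)/\alpha\to1$ by Theorem~\ref{thm:shape}. For the random half-spaces $A_n$ of the introduction and $s=\rho(y)$,
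\[
\E B_{A_n}(0,y)=\frac1n\int_0^n\bigl(m(\alpha)-m(\alpha-s)\bigr)\,d\alpha=\frac1n\int_{n-s}^nm(\alpha)\,d\alpha+o(1)\to s .
\]
So these half-spaces do form a $\rho$-sequence.

We write $\KL(Q\,|\,P)$ for relative entropy, and recall that for every event $E$,
\begin{equation}\label{eq:entropy}
Q(E)\log\frac1{P(E)}\le\KL(Q\,|\,P)+\log2 .
\end{equation}
Marginals of log-concave functions are log-concave (Pr\'ekopa's theorem \cite{Pr}). Hence $t\mapsto\mu(t,\infty)$ is log-concave, and
\begin{equation}\label{eq:nbu}
\mu(s+t,\infty)\le\mu(s,\infty)\,\mu(t,\infty)\qquad(s,t\ge0).
\end{equation}
A log-concave density on $\R$ with standard deviation $\sigma$ is unimodal, is bounded by $1/\sigma$, and has fourth central moment at most $C\sigma^4$; see \cite[Section 5]{LV}.

Given a finite set $S$ of sources with starting times $c_x$, we say that $z$ is \emph{reached} at time $t(z)=\min_{x\in S}(c_x+\tau(x,z))$. List the sites as $z_1,z_2,\dots$ in the order in which they are reached, breaking ties by a fixed rule. The first lemma extends a familiar restart property of the exponential model.

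\begin{lem}\label{lem:restart}
Let $N$ be a stopping time for the sequence $(z_i,t(z_i))$, and on $\{N<\infty\}$ put $Y=z_N$. On an enlarged probability space there are weights $\tilde\tau$, which are i.i.d.\ with law $\mu$ conditionally on $(z_i,t(z_i))_{i\le N}$, such that on $\{N<\infty\}$,
\[
t(z)\le t(Y)+\tilde\tau(Y,z)\qquad\text{for all }z\in\Z^d .
\]
\end{lem}

\begin{proof}
Condition on the stopped sequence and on the weights of the edges with both endpoints in $V=\{z_1,\dots,z_N\}$. The other weights are independent. An edge with no endpoint in $V$ has law $\mu$, and for it we set $\tilde\tau_e=\tau_e$. An edge from $z_i$ to $V^c$ has law $\mu$ conditioned to exceed $t(Y)-t(z_i)$. By \eqref{eq:nbu} we can choose $\tilde\tau_e$ with law $\mu$ so that $t(z_i)+\tau_e\le t(Y)+\tilde\tau_e$. Inside $V$ sample $\tilde\tau$ afresh. The assertion is trivial for $z\in V$. For other $z$, follow the $\tilde\tau$-geodesic from $Y$ to $z$, starting from its last visit to $V$.
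\end{proof}

The second lemma says that a passage time which fluctuates by $\Delta$ can be lowered by any multiple of $\Delta$ at bounded cost. For concave functions of Gaussian variables this follows from Ehrhard's inequality \cite{E}. Passage times are only semiconcave functions of Gaussian variables, so we argue with F\"ollmer's drift, in the manner of \cite{L}.

\begin{lem}\label{lem:extrapolate}
For $\delta,K>0$ there are $c,C>0$, depending only on $\delta$, $K$ and $\mu$, such that the following holds. If $T=\tau(0,y)$ satisfies $\PP(T\le s)\ge\delta$ and $\PP(T\ge s+\Delta)\ge\delta$, then
\[
\PP(T\le s-K\Delta+C)\ge c.
\]
\end{lem}

\begin{proof}
Let $\varphi$ and $\Phi$ be the standard Gaussian density and distribution function, let $q$ be the quantile function of $\mu$, and put $F=q\circ\Phi$. We first check that $F''$ is bounded above. The function $J=f\circ q$ is positive and concave on $(0,1)$, because $J'=(\log f)'\circ q$. So $-J'(p)\le J(p)/(1-p)$. The derivative $F'=\varphi/J(\Phi)$ is locally Lipschitz, and at almost every $x$,
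\[
F''=F'\cdot\Bigl(-x-\frac{\varphi J'(\Phi)}{J(\Phi)}\Bigr)\le F'\cdot\Bigl(\frac{\varphi}{1-\Phi}-x\Bigr).
\]
For $x\ge0$ the last bracket is at most $C/(1+x)$, while $F'\le C(1+x)$ because $J(p)\ge c(1-p)$ for $p\ge1/2$. For $x\le0$ the bracket is at most $1+|x|$. Since $p/J(p)$ is nondecreasing,
\[
\frac p{J(p)}\log\frac1{2p}\le\int_p^{1/2}\frac{dr}{J(r)}\le q(1/2)\qquad(p<1/2).
\]
Hence $\Phi/J(\Phi)\le C/(1+x^2)$ and $F'\le C/(1+|x|)$ for $x\le 0$. Thus $F''\le2\kappa$ for some constant $\kappa>0$.

After halving $\delta$, we may replace $T$ by the minimum over self-avoiding paths in a large box. Writing $\tau_e=F(\xi_e)$, we regard $T$ as a function of a finite-dimensional standard Gaussian vector $\xi$. The function $T(\xi)-\kappa|\xi|^2$ is a minimum of concave functions, and so is concave.

We use two facts about a standard Brownian motion $W$ \cite[Proposition 1 and Theorem 2]{L}. First, for an adapted drift $u$, the law of $W_1+\int_0^1u_t\,dt$ has entropy at most $\frac12\E\int_0^1|u_t|^2dt$ relative to the law of $W_1$. Second, if $E$ has Gaussian measure $p>0$, then the solution of
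\[
dX_t=dW_t+\nabla\log h_t(X_t)\,dt,\qquad X_0=0,\qquad h_t(x)=\PP(x+W_{1-t}\in E),
\]
has $X_1\in E$, and its drift $u$ satisfies $\frac12\E\int_0^1|u_t|^2dt=\log(1/p)$. The solution is strong, because the coefficient is smooth for $t<1$.

Using the same $W$, let $X$ and $Y$ be the terminal values for the sets $\{T\ge s+\Delta\}$ and $\{T\le s\}$. Put $V=Y+K(Y-X)$. The law of $V$ has relative entropy at most $(2K+1)^2\log(1/\delta)$, and $\E|X-Y|^2\le8\log(1/\delta)$. Concavity gives
\[
T(V)\le(K+1)T(Y)-KT(X)+\kappa K(K+1)|X-Y|^2 .
\]
So $T(V)\le s-K\Delta+C$ with probability at least $1/2$, and \eqref{eq:entropy} finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Fix distinct sites $x_1,x_2$ and starting times $c_1,c_2\in\R$. Species $j$ \emph{wins} a set $A$ if $c_j+\tau(x_j,A)$ is smaller than the corresponding quantity for the other species. Almost surely every site has a winner, and so does any given set not containing $x_1$ or $x_2$. An edge \emph{belongs} to the species that wins whichever of its endpoints is reached first.

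A species spreads only along edges that belong to it. The next lemma uses this to give the benefit of a favorable event to one species alone. It resembles the change of the rate of one type in the two-type Richardson model \cite{HP}, but applies to an arbitrary decreasing event.

\begin{lem}\label{lem:coupling}
Let $E$ be a decreasing event of positive probability that depends on finitely many edges, and let $j\in\{1,2\}$. There is a coupling of configurations $\tau'\le\tau''\le\tau$ such that:
\begin{enumerate}
\item $\tau$ has law $\PP$ and $\tau'$ has law $\PP(\,\cdot\,|E)$;
\item the law of $\tau''$ has entropy at most $\log(1/\PP(E))$ relative to $\PP$;
\item $\tau''_e=\tau'_e$ if $e$ belongs to species $j$ in the configuration $\tau''$, and $\tau''_e=\tau_e$ otherwise.
\end{enumerate}
The same holds if the weights of finitely many edges on which $E$ does not depend are frozen at given values.
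\end{lem}

\begin{proof}
Let $U_e$ be independent uniform variables, and let $\tau_e$ be the $U_e$-quantile of $\mu$. We run the competition for $\tau''$ and define the weights as we go. When a site is reached, we reveal one at a time those of its edges that have not yet been revealed. The revealed values of $\tau''$ then determine the next site to be reached and its winner.

Suppose that $e$ is the $i$th edge revealed. Let $\mu_i$ be the conditional law of the weight of $e$ under $\PP(\,\cdot\,|E)$, given that the previously revealed edges have their $\tau'$-values. Let $\tau'_e$ be the $U_e$-quantile of $\mu_i$, and define $\tau_e''$ by (3). As $E$ is decreasing, $d\mu_i/d\mu$ is nonincreasing, so $\tau'_e\le\tau_e$. The three configurations agree off a finite set, so every edge is eventually revealed.

For a cylinder event $G$, the probability of $G$ under $\PP(\,\cdot\,|E)$, given the first $i$ revealed values of $\tau'$, is a martingale in $i$ that ends at $1_G(\tau')$. This proves (1). Next, let $M_i$ be the $\PP$-probability of $E$ given these values. Then
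\[
\sum_{i\le n}\E\KL(\mu_i\,|\,\mu)=\sum_{i\le n}\E\log\frac{M_i}{M_{i-1}}\le\log\frac1{\PP(E)} .
\]
The sequence of revealed values of $\tau''$ determines $\tau''$, and it would be i.i.d.\ with law $\mu$ if $\tau''$ had law $\PP$. Given the whole past, its $i$th term has law $\mu_i$ or $\mu$. So (2) follows from the chain rule and the convexity of relative entropy. Freezing some weights changes nothing in this argument.
\end{proof}

\begin{prop}\label{prop:agree}
Let $(A_n)$ and $(A_n')$ be $\rho$-sequences, jointly independent of the weights. The probability that $A_n$ and $A_n'$ have the same winner tends to $1$.
\end{prop}

\begin{proof}
Let $w_n$ be the conditional probability, given the weights, that $A_n$ and $A'_n$ are won by different species. If the proposition fails, then along a subsequence $w_n$ converges in the weak-$*$ topology of $L^\infty(\PP)$ to some $w\neq0$. Choose $\kappa>0$ so that $U=\{w>\kappa\}$ has positive probability, and let $K>16/\kappa$. By Theorem~\ref{thm:tail} there is $p>0$ such that
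\begin{equation}\label{eq:goody}
\PP\bigl(\tau(0,y)\le\rho(y)-K\psi(y)\bigr)>p
\end{equation}
for sites $y$ with $\psi(y)$ arbitrarily large.

By \eqref{eq:entropy} there is $\theta>0$ such that $P(G)\le\theta$ and $\KL(Q\,|\,P)\le\log(1/p)$ imply $Q(G)\le1/4$. By martingale convergence there is an event $\mathcal C$ of positive probability, depending on a finite set $F$ of edges, with $\PP(U^c\,|\,\mathcal C)\le\theta$. Write $\PP_{\mathcal C}$ and $\E_{\mathcal C}$ for conditioning on $\mathcal C$, and let $W=\sum_{e\in F}\tau_e$.

Take $y$ as in \eqref{eq:goody}. Let $E$ be the event that, when the weights in $F$ are set to zero, some path from $0$ to $y$ within a certain box has passage time at most $\rho(y)-K\psi(y)$. We take the box so large that $\PP(E)\ge p$. Choose a species $j$ that wins $y$ with probability at least $1/2$ under $\PP_{\mathcal C}(\,\cdot\,|E)$, and let $j'$ be the other one. Sample the weights in $F$ from $\PP_{\mathcal C}$, freeze them, and apply Lemma~\ref{lem:coupling}, independently of the targets. The law of $\tau''$ has entropy at most $\log(1/p)$ relative to $\PP_{\mathcal C}$. So it is absolutely continuous with respect to $\PP$, and $\tau''\in U$ with probability at least $3/4$. Let $S$ be the event that $j$ wins $y$ in $\tau'$. Along our subsequence,
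\begin{equation}\label{eq:lower}
\lim_n\E_{\mathcal C}[1_S\,w_n(\tau'')]=\E_{\mathcal C}[1_S\,w(\tau'')]\ge\kappa/4 .
\end{equation}

We now bound the same limit from above. On $S$, let $z_0=x_j,z_1,\dots$ be the $\tau'$-geodesic from $x_j$ to $y$. In $\tau'$, species $j$ wins each $z_i$. Suppose that $\tau''=\tau'$ on this path up to $z_i$. As $\tau''\ge\tau'$, species $j$ also wins $z_i$ in $\tau''$, at the same time as in $\tau'$, and $z_{i+1}$ is reached later. So the next edge belongs to $j$, and $\tau''=\tau'$ on it as well. By induction $\tau''(x_j,y)=\tau'(x_j,y)$. Hence, for any $A$,
\[
\tau''(x_j,A)\le\tau(x_j,0)+W+\rho(y)-K\psi(y)+\tau(y,A).
\]
If $j'$ wins $A$ in $\tau''$, then every edge of its geodesic to $A$ belongs to $j'$, and therefore
\[
\tau''(x_{j'},A)=\tau(x_{j'},A)\ge\tau(0,A)-\tau(0,x_{j'}).
\]
Put $R=W+|c_1-c_2|+\tau(0,x_1)+\tau(0,x_2)$. We have shown that if $S$ occurs and $j'$ wins $A$ in $\tau''$, then in the configuration $\tau$,
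\begin{equation}\label{eq:slack}
\bigl(\rho(y)-B_A(0,y)\bigr)_++R\ge K\psi(y).
\end{equation}

By \eqref{eq:rhoseq} and the inequality $B_A(0,y)\le\tau(0,y)$,
\[
\limsup_n\E\bigl(\rho(y)-B_{A_n}(0,y)\bigr)_+=\limsup_n\E\bigl(B_{A_n}(0,y)-\rho(y)\bigr)_+\le\psi(y).
\]
Setting the weights in $F$ to zero changes $B_A(0,y)$ by at most $W$ and makes it independent of $\mathcal C$. So, for $A=A_n$, the $\E_{\mathcal C}$-expectation of the left side of \eqref{eq:slack} has upper limit at most $\psi(y)+C'$, where $C'$ does not depend on $y$. The same holds for $A'_n$. We may assume that $\psi(y)\ge C'$. If the two targets have different winners then $j'$ wins one of them, so by Markov's inequality the limit in \eqref{eq:lower} is at most $4/K<\kappa/4$. This is a contradiction.
\end{proof}

Apply the proposition with $c_2-c_1$ ranging over the rationals. Since $|B_A(x_1,x_2)|\le\tau(x_1,x_2)$, it follows that $B_{A_n}(x_1,x_2)-B_{A'_n}(x_1,x_2)\to0$ in probability. Taking two subsequences of one $\rho$-sequence shows that $B_{A_n}$ is Cauchy in probability. Taking two independent $\rho$-sequences shows that the limit $B^\rho$ is a function of the weights alone and is the same for all $\rho$-sequences. It is translation-covariant, because translates of a $\rho$-sequence are $\rho$-sequences. It is also additive, satisfies $|B^\rho|\le\tau$, and has $\E B^\rho(0,y)=\rho(y)$.

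\begin{claim}\label{cl:pointer}
Almost surely each $x$ has exactly one neighbor $x'$ with $B^\rho(x,x')=\tau_{\{x,x'\}}$.
\end{claim}

\begin{proof}
For $x\notin A$, call $\tau_{\{x,x'\}}-B_A(x,x')\ge0$ the slack of the neighbor $x'$. The first step of $\Gamma(x,A)$ has slack $0$, which gives existence in the limit. Suppose that all edges at $x$ have weight greater than $\varepsilon$, and that two neighbors $x',x''$ have slack less than $\varepsilon$. Then the geodesics from $x'$ and $x''$ to $A$ avoid $x$. Let $\beta$ be the value of $B_A(x,x')$ in the lattice with the edge $e=\{x,x'\}$ deleted. The route through $x''$ shows that $0\le\beta-B_A(x,x')\le\varepsilon$, so $|\beta-\tau_e|\le\varepsilon$. But $\beta$ is independent of $\tau_e$, and $f$ is bounded. Hence the probability that two neighbors have slack less than $\varepsilon$ is at most $C\varepsilon$, uniformly in $A$. This gives uniqueness in the limit.
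\end{proof}

Let $\Gamma_x^\rho$ be the path from $x$ that always steps to the neighbor given by the claim. Then $\Gamma(x,A_n)\to\Gamma_x^\rho$ in probability, so $\Gamma_x^\rho$ is an infinite geodesic. Two of these paths coalesce if they meet. The increments of $B^\rho$ have all moments, so the ergodic theorem for additive cocycles with more than $d$ moments \cite{BD} gives $B^\rho(x,z)=\rho(z)+o(|z|)$ almost surely. Along $\Gamma_x^\rho$ we have $B^\rho(x,z)=\tau(x,z)$, and so $\rho(z)/g(z)\to1$ by Theorem~\ref{thm:shape}. The following claim completes the proof of Theorem~\ref{thm:main}.

\begin{claim}
For $x,y\in\Z^d$, the event $D=\{\Gamma^\rho_x\cap\Gamma^\rho_y=\varnothing\}$ has probability $0$.
\end{claim}

\begin{proof}
Let $t$ be an independent variable with law $\mu$, and let $\tau^e$ be the configuration in which $\tau_e$ is replaced by $t$. Pass to a $\rho$-sequence along which Busemann functions and geodesics converge almost surely, in $\tau$ and hence in every $\tau^e$. Let $e_k$ be the $k$th edge of $\Gamma^\rho_x$, and put $\tau^{(k)}=\tau^{e_k}$ and $G_k=\{t<\tau_{e_k}\}$. Lowering a weight on a geodesic does not change that geodesic. So on $G_k$ the path $\Gamma_x^\rho$ is the same in $\tau$ and $\tau^{(k)}$, and for every event $H$,
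\[
\PP(G_k,\ \tau^{(k)}\in H)\le\sum_e\PP\bigl(\tau^e\in H,\ e_k(\tau^e)=e\bigr)=\PP(H).
\]
A measurable real function $\phi$ of the weights can be approximated in probability by functions of finitely many weights, and $e_k$ leaves every finite set. So this inequality implies that $1_{G_k}(\phi(\tau^{(k)})-\phi(\tau))\to0$ in probability. We use this for $\phi=1_D$ and for $\phi=B^\rho(x,y)$.

If $G_k$ occurs and $\tau^{(k)}\in D$, then for large $n$ the $\tau^{(k)}$-geodesic from $y$ to $A_n$ avoids $e_k$. The modification therefore leaves $\tau(y,A_n)$ unchanged, and lowers $B^\rho(x,y)$ by $\tau_{e_k}-t$. It follows that $\PP(D,\ \tau_{e_k}-t>\delta)\to0$ for every $\delta>0$. Writing $t_0$ for the minimum of the support of $\mu$, we get $\PP(D,\ \tau_{e_k}>t_0+2\delta)\to0$. On the other hand, if $\delta$ is small, counting paths shows that almost surely at least half the edges of every long self-avoiding path from $x$ have weight above $t_0+2\delta$. Averaging over $k$ gives $\PP(D)=0$.
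\end{proof}

\section{Proof of Theorems \ref{thm:points} and \ref{thm:cones}}\label{sec:points}

Suppose that $\rho_1$ and $\rho_2$ support $B_\mu$ at the same point. Then $\rho=(\rho_1+\rho_2)/2$ is supporting. Tossing a fair coin to choose between a $\rho_1$-sequence and a $\rho_2$-sequence produces a $\rho$-sequence. By Theorem~\ref{thm:main} its limit does not depend on the coin, so $B^{\rho_1}=B^{\rho_2}$, and taking means gives $\rho_1=\rho_2$. Thus $g$ is differentiable away from $0$, and by convexity its gradient is continuous there.

Put $m(z)=\E\tau(0,z)$, so that $\E B_z(0,y)=m(z)-m(z-y)$. For $z\neq0$ let
\[
\varepsilon_y(z)=|m(z)-m(z-y)-\nabla g(z)\cdot y| .
\]
This is bounded in $z$. We claim that its average over $\Lambda_n\setminus\{0\}$ tends to $0$. By tiling, it is enough to prove the same for its average over a cube $Q_n\subseteq\Lambda_n\setminus\Lambda_{\delta n}$ of side $\lfloor n^{2/3}\rfloor$, for each $\delta>0$ and each sequence of such cubes. Passing to a subsequence, we may assume that their directions converge to some $u$. Let $\rho=\nabla g(u)$, and let $X_n$ be uniform on $Q_n$. For each $y$, we have $g(z)-g(z-y)\to\rho(y)$ uniformly on $Q_n$. The average of $(m-g)(z)-(m-g)(z-y)$ over $Q_n$ reduces to boundary terms, and is $O(n^{1/2-2/3}\log n)$ by Theorem~\ref{thm:rate}. So $(\{X_n\})$ is a $\rho$-sequence. By Theorem~\ref{thm:main} and domination, $B_{X_n}(0,y)\to B^\rho(0,y)$ in $L^1$. Conditioning on $X_n$ gives $\E\varepsilon_y(X_n)\to0$, as claimed.

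By a diagonal argument there is a set $\mathcal T$ of density one along which $\varepsilon_y(z)\to0$ for every $y$. Any sequence in $\mathcal T$ that tends to infinity in direction $u$ is then a $\nabla g(u)$-sequence. This proves Theorem~\ref{thm:points}.

Now fix $x_1,\dots,x_k$ and $u\ne0$, and let $\rho=\nabla g(u)$. By coalescence, for $i\ne j$ the number $B^\rho(x_i,x_j)$ is the difference of the passage times of two finite paths with different edge sets. It is therefore almost surely nonzero, and a unique index $J(u)$ minimizes $B^\rho(x_i,0)$. By Theorem~\ref{thm:points}, the species that colonizes $z$ converges in probability to $J(u)$ as $z\to\infty$ in $\mathcal T$ in direction $u$. In particular, on the unit sphere $J$ is a pointwise limit in probability of jointly measurable processes, so it has a jointly measurable version. Extend this version by $J(u)=J(u/|u|)$, and put $\mathcal K_i=\{J=i\}$. Then
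\[
\int_{[-1,1]^d}\PP\bigl(\lfloor nu\rfloor\notin C_{J(u)}\bigr)\,du\to0 .
\]
Indeed, the set of $u$ with $\lfloor nu\rfloor\notin\mathcal T$ has vanishing volume, and on the rest we can apply bounded convergence. This proves Theorem~\ref{thm:cones}.

\section{Proof of Theorem \ref{thm:tail}}\label{sec:tail}

The quantity $Z$ satisfies the triangle inequality and is additive along geodesics. In particular $\psi$ is subadditive. Since $\E Z(0,y)\ge g(y)-\rho(y)\ge0$, we have $\E[Z(0,y)_-]\le\psi(y)$. So Theorem~\ref{thm:power} gives
\begin{equation}\label{eq:psipower}
\psi(y)\ge\tfrac12|y|^\eta\qquad\text{for large }|y|.
\end{equation}
Most of the section is devoted to the following statement.

\begin{prop}\label{prop:half}
$\limsup_{|y|\to\infty}\PP\bigl(Z(0,y)\le\psi(y)/2\bigr)>0$.
\end{prop}

Let us first deduce the theorem from it. Write $\psi=\psi(y)$. Passage times are concave in the weights, so $G(s)=\PP(Z(0,y)\ge s)$ is log-concave, by Pr\'ekopa's theorem applied in large boxes. Also $G(-2\psi)\ge1/2$. If $q=G(3\psi/4)$ is less than $1/2$, then $G(3\psi/4+s)\le q(2q)^{s/(3\psi)}$ for $s>0$, and hence
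\[
\psi=\int_0^\infty G(s)\,ds\le\frac{3\psi}4+\frac{3q\psi}{\log(1/(2q))} .
\]
Thus in any case $q\ge1/10$. Along a sequence given by the proposition, apply Lemma~\ref{lem:extrapolate} with $s=\rho(y)+\psi/2$, $\Delta=\psi/4$, and $4K+3$ in place of $K$. Since $\psi\to\infty$, Theorem~\ref{thm:tail} follows.

We shall show that if the proposition fails, then $\psi$ grows almost linearly, contrary to Theorem~\ref{thm:rate}. As in \cite{A97}, we cut a geodesic into pieces according to the value of $\psi$ on its increments. To avoid a union bound over all possible endpoints of the pieces, we move the endpoints to a net of bounded cardinality by means of the next lemma.

\begin{lem}\label{lem:round}
Let $x,x'\in\Z^d$ and $b>0$. Let $S,S'$ be finite sets such that $\psi(X-x)\le b$ for $X\in S$ and $\psi(x'-Y)\le b$ for $Y\in S'$. Then for every $s$,
\[
\PP\Bigl(\min_{X\in S,\,Y\in S'}Z(X,Y)\le s\Bigr)\le4\,\PP\bigl(Z(x,x')\le s+4b\bigr).
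\]
\end{lem}

\begin{proof}
Grow from $S$ with starting times $\rho(X)$, so that $t(z)-\rho(z)=\min_{X\in S}Z(X,z)$. Stop at the first $Y\in S'$ for which this is at most $s$. By Lemma~\ref{lem:restart} and Markov's inequality, given that we stop, we have $\min_{X\in S}Z(X,x')\le s+2b$ with probability at least $1/2$. Now start over, grow from $x'$, and stop at the first $X\in S$ with $Z(X,x')\le s+2b$. In the same way, given that we stop, $Z(x,x')\le s+4b$ with probability at least $1/2$.
\end{proof}

\begin{lem}\label{lem:partial}
For $s>0$, the probability that $Z(z,y)\le-s$ for some $z\in\Gamma(0,y)$ is at most $\psi(y)/s$.
\end{lem}

\begin{proof}
By the symmetry $x\mapsto y-x$ we may replace $Z(z,y)$ by $Z(0,z)$. Grow from $0$, and stop at the first site $Y$ such that $Y=y$ or $Z(0,Y)\le-s$. Since $\tau(0,Y)\le\tau(0,y)$, \eqref{eq:peierls} gives $\E|Y|<\infty$. Let $A_n$ be the half-space $\rho$-sequence and put $\beta_n(z)=\E B_{A_n}(0,z)$. Lemma~\ref{lem:restart} gives $\tau(0,A_n)\le\tau(0,Y)+\tilde\tau(Y,A_n)$, so $\E\beta_n(Y)\le\E\tau(0,Y)$. As $|\beta_n(z)|\le C|z|$, we may let $n\to\infty$ and obtain
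\[
0\le\E Z(0,Y)\le\psi(y)-s\,\PP(Z(0,Y)\le-s).
\]
The lemma follows, because the sites of $\Gamma(0,y)$ are reached no later than $y$.
\end{proof}

Let $C_0$ be the maximum of $\psi$ over the neighbors of $0$. For $a\ge C_0$, let $V(a)$ be the connected component of $0$ in $\{y\in\Z^d:\psi(y)\le a\}$. These sets are finite, and $V(a)+V(b)\subseteq V(a+b)$. Define
\[
D(a)=\max\{|\det(y_1,\dots,y_d)|:y_1,\dots,y_d\in V(a)\}.
\]
Fix a maximizing $d$-tuple, let $\mathbb L(a)$ be the lattice that it generates, and put $\Pi(a)=\sum_i[-1,1]y_i$. By Cramer's rule, $V(a)\subseteq\Pi(a)$. For positive integers $k$ and large $a$ we have
\begin{equation}\label{eq:D}
D(ka)\ge k^dD(a),\qquad c\,a^{d+2/3}\le D(a)\le Ca^{d/\eta}.
\end{equation}
The first inequality holds because $ky_i\in V(ka)$, and the last follows from \eqref{eq:psipower}. For the middle one, take a lattice path from $0$ that stays within bounded distance of a ray on which $\rho=g$. Along it, $\psi(y)\le C|y|^{1/2}\log(2+|y|)$ by Theorem~\ref{thm:rate}. So $V(a)$ contains a vector of length at least $a^{5/3}$. It also contains the vectors of length $\lfloor a/C_0\rfloor$ along the axes.

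\begin{lem}\label{lem:cover}
For $a\ge C_0$, we have $\Z^d=\mathbb L(a)+V(2da)=\mathbb L(a)-V(2da)$.
\end{lem}

\begin{proof}
Let $\gamma_i\colon[0,1]\to\R^d$ trace a lattice path in $V(a)$ from $0$ to $y_i$. The map $(t_i)\mapsto\sum_i\gamma_i(t_i)$ from $\R^d/\Z^d$ to $\R^d/\mathbb L(a)$ is homotopic to the isomorphism $(t_i)\mapsto\sum_it_iy_i$. It has nonzero degree, and so it is onto. Thus each $z\in\Z^d$ is congruent modulo $\mathbb L(a)$ to some $\sum_i\gamma_i(t_i)$. This point is the sum of $d$ elements of $V(a)$ and an integer vector of $\ell^1$-norm at most $d$, so it lies in $V(da+dC_0)\subseteq V(2da)$. For the second identity, apply the first to $-z$.
\end{proof}

Assume from now on that Proposition~\ref{prop:half} is false. Since each $Z(0,y)$ is bounded below, this implies
\begin{equation}\label{eq:H}
\delta(b):=\sup_{y\in\Z^d}\PP\bigl(Z(0,y)\le\psi(y)/2-b\bigr)\to0\qquad\text{as }b\to\infty.
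\end{equation}
Put $\varepsilon=1/(80d)$ and $C_1=d!\,256^d$.

\begin{claim}\label{cl:linear}
Fix $R$ and a positive integer $K$. If $a$ is large enough and $D(a)\le R\,D(\varepsilon a)$, then $D(Ka)\le C_1K^dD(a)$.
\end{claim}

\begin{proof}
Let $b=a/40=2d\varepsilon a$, $\Pi=\Pi(a)$ and $M=64K$, and define
\[
\tilde\psi(z)=\min\{\psi(z+w):w\in V(b)+V(b)\}.
\]
We cut a path into successive \emph{pieces}: a piece that starts at $X$ ends at the first subsequent site $Y$ with $\tilde\psi(Y-X)>a/2$. The last piece may be incomplete.

We first show that the displacement of any piece lies in $4\Pi$. Let $z_0=0,z_1,\dots$ be a lattice path along which $\tilde\psi\le a/2$. Choose $w_i\in V(b)+V(b)$, with $w_0=0$, so that $p_i=z_i+w_i$ has $\psi(p_i)\le a/2$. Each $w_i$ is joined to $0$ within $\{\psi\le 2b\}$. So the identity
\[
p_i+w_{i+1}+(z_{i+1}-z_i)=p_{i+1}+w_i
\]
shows that $p_i$ and $p_{i+1}$ are joined within $\{\psi\le a/2+2b+C_0\}\subseteq\{\psi\le a\}$. Hence $p_i\in V(a)$ and $z_i\in3\Pi$ for all $i$. One further step stays in $4\Pi$.

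Let $\mathcal N=\mathbb L(\varepsilon a)\cap(4M+1)\Pi$. A fundamental domain of $\mathbb L(\varepsilon a)$ lies in $d\,\Pi$, so comparing volumes gives $|\mathcal N|\le(8M+2+2d)^dR$. Let $\mathcal G$ be the event that
\[
Z(X,Y)>\psi(x'-x)/2-5b\qquad\text{for all }x,x'\in\mathcal N,\ X\in x+V(b),\ Y\in x'-V(b).
\]
By Lemma~\ref{lem:round} and \eqref{eq:H}, $\PP(\mathcal G^c)\le4|\mathcal N|^2\delta(b)<1/2$ when $a$ is large. Consider a complete piece with endpoints $X,Y\in4M\Pi$. By Lemma~\ref{lem:cover} there are $x,x'\in\mathcal N$ with $X\in x+V(b)$ and $Y\in x'-V(b)$. Then $\psi(x'-x)\ge\tilde\psi(Y-X)>a/2$. So on $\mathcal G$ we have $Z(X,Y)>a/4-5b=a/8$.

Now suppose that some $y\in V(Ka)$ lies outside $4M\Pi$. Then $\Gamma(0,y)$ has at least $M$ complete pieces, and the first $M$ have their endpoints in $4M\Pi$. If $z$ is the end of the $M$th piece, then on $\mathcal G$,
\[
Z(0,y)-Z(z,y)=Z(0,z)>Ma/8=8Ka .
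\]
So on $\mathcal G$ either $Z(0,y)\ge4Ka$ or $Z(z,y)\le-4Ka$. By Markov's inequality and Lemma~\ref{lem:partial}, each alternative has probability at most $1/4$. This contradicts $\PP(\mathcal G)>1/2$. Therefore $V(Ka)\subseteq256K\Pi$, which gives the claim.
\end{proof}

Take $R>\max(\varepsilon^{-d/\eta},C_1\varepsilon^{-d})$, and let $K\ge C_1^2$ be a multiple of $1/\varepsilon$. By the upper bound in \eqref{eq:D}, there are arbitrarily large $a$ with $D(a)\le R\,D(\varepsilon a)$. For such an $a$, the claim and the first inequality in \eqref{eq:D} give
\[
D(Ka)\le C_1K^dD(a)\le C_1\varepsilon^{-d}D(\varepsilon Ka)\le R\,D(\varepsilon Ka).
\]
So the claim applies again at $Ka$. By induction, $D(K^ja)\le K^{j(d+1/2)}D(a)$ for all $j$. This contradicts the lower bound in \eqref{eq:D}, and proves Proposition~\ref{prop:half}.

\section{Proof of Theorem \ref{thm:power}}\label{sec:power}

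Write $\gamma=\Gamma(0,y)$, $T=\tau(0,y)$ and $n=\|y\|_\infty$. If the theorem fails, there is a sequence of sites $y$ with $n\to\infty$ and
\begin{equation}\label{eq:contra}
\inf_s\E|T-s|\le n^{o(1)} .
\end{equation}
All limits in this section are taken along this sequence.

We shall find two portions of $\gamma$ whose passage times fluctuate much more than their sum. The first portion can then be made faster with almost no effect on its law. An entropy bound will show that this has almost no effect on the conditional law of the distant weights either. So the second portion fails to compensate, and this will be a contradiction.

For $t\le n$, let $\gamma^t$ be the part of $\gamma$ up to its first visit to $\partial\Lambda_t=\{\|x\|_\infty=t\}$. Let $\mathcal F_t$ be generated by the weights of the edges of $\Lambda_t$, meaning those with both endpoints in $\Lambda_t$. For $s\le t$, let $u(s,t)$ be $\PP(\gamma^s=\pi\,|\,\mathcal F_t)$ evaluated at $\pi=\gamma^s$, and put
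\[
H(s,t)=-\E\log u(s,t).
\]
This conditional entropy increases with $s$ and decreases with $t$. Given $\mathcal F_t$, the path $\gamma^s$ is determined by its endpoint, so $0\le H(s,t)\le C\log n$. As in \cite{BDKY}, we shall use such a logarithmic bound to find scales at which the increments of entropy are bounded.

Let $I$ be a nonempty set of edges of $\gamma$, chosen as a function of $\gamma$, and let $\cO(I)$ consist of $\gamma$ and the weights outside $I$. List the edges of $I$ in their order along $\gamma$, and let $P_0=0,P_1,P_2,\dots$ be the partial sums of their weights. A path is a geodesic exactly when none of its segments is slower than a \emph{detour}, that is, a path that has the same endpoints as the segment and uses no edge of the original path. So, given $\cO(I)$, the partial sums have a density proportional to
\begin{equation}\label{eq:gibbs}
\prod_if(P_i-P_{i-1})\prod_{i<j}1\{P_j-P_i\le c_{ij}\},
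\end{equation}
where the $c_{ij}\le\infty$ are functions of $\cO(I)$. This density is log-concave.

Let $h(I)$ be the conditional differential entropy of $T$ given $\cO(I)$, averaged over $\cO(I)$. It increases with $I$. It is at most the entropy of $T$, which is at most $\log(2e\,\E|T-s|)$ for every $s$. So $h(I)\le o(\log n)$, uniformly in $I$, by \eqref{eq:contra}. For $s<t$, let $I(s,t)$ be the set of edges of $\gamma^t$ that are not edges of $\Lambda_s$, and write $h(s,t)=h(I(s,t))$.

\begin{claim}\label{cl:scale}
There are integers $a<a'<b<b'<b''\le n$, depending on $y$, such that with $I_0=I(a',b)$ and $I_1=I(b',b'')$:
\begin{enumerate}
\item $L=\log u(b,b')-\log u(a,a')$ is bounded in $L^1$;
\item $h(I_0\cup I_1)-h(I_i)\to0$ for $i=0,1$;
\item the probability of $G=\{\tau(\gamma^b\setminus\gamma^{a'})<\tau(\partial\Lambda_b,\partial\Lambda_{b'})\}$ tends to $1$.
\end{enumerate}
\end{claim}

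\begin{proof}
We begin with a lower bound on $h$. The variables $\zeta_e=-\log\mu[0,\tau_e]$ are i.i.d.\ exponential. Let $e_t\in I(t-1,t)$ be the last edge of $\gamma^t$. Given $\cO(\{e_t\})$, its weight has the law $\mu$ conditioned to lie below a threshold. Hence
\[
h(t-1,t)\ge-\log\|f\|_\infty-\E\zeta_{e_t}.
\]
Bounding $\zeta_{e_t}$ by the maximum of $\zeta$ over $\Lambda_n$, we see that $|h(s,t)|\le C\log n$ for all $s<t\le n$. On average more is true. Choose $C$ with $\E\exp((\zeta_e-C\tau_e)/2)\le1/(4d)$. Summing over all self-avoiding paths from $0$ and using Jensen's inequality gives $\E\sum_{e\in\gamma}\zeta_e\le C\,\E T+2\log2$. Since $\E T=O(n)$, it follows that $\sum_{t\le n}\E\zeta_{e_t}=O(n)$.

Let $\bar h(m)$ and $\bar H(m)$ be the averages of $h(r,r+m)$ and $H(r,r+m)$ over $1\le r\le n/2$. Shifting the range of $r$ by $O(\sqrt n)$ changes these averages by $o(1)$. The function $\bar h$ is nondecreasing, with values between $-C$ and $o(\log n)$. The function $\bar H$ is nonincreasing, with values between $0$ and $C\log n$.

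There are at least $c\log n$ powers $m$ of $3$ in $[n^{1/4},n^{1/2}]$. At least half of them satisfy $\bar H(m)-\bar H(3m)\le C$. For fixed $k$, the sum of $\bar h(9m)-\bar h(3^{-k}m)$ over all of them is $o(\log n)$. Letting $k\to\infty$ slowly, we obtain such an $m$ and an integer $1\le\ell=o(m)$ with
\[
\bar H(m)-\bar H(3m)\le C,\qquad\bar h(4m)-\bar h(\ell)\to0 .
\]
Consider the three nonnegative quantities
\begin{gather*}
[H(r+2m,r+3m)-H(r,r+3m)]+[H(r,r+m)-H(r,r+3m)],\\
2h(r,r+4m)-h(r+m,r+m+\ell)-h(r+3m,r+3m+\ell),\\
\E\tau(\gamma^{r+m+\ell}\setminus\gamma^{r+m}).
\end{gather*}
Their averages over $r$ are $O(1)$, $o(1)$ and $O(\ell)$, respectively. By Markov's inequality there is an $r$ for which all three satisfy bounds of the same orders. Put
\[
a=r,\quad a'=r+m,\quad b=a'+\ell,\quad b'=r+3m,\quad b''=b'+\ell .
\]
Then (2) holds because $I_0\cup I_1\subseteq I(r,r+4m)$. By \eqref{eq:peierls}, $\tau(\partial\Lambda_b,\partial\Lambda_{b'})\ge c_0m$ with probability tending to $1$, which gives (3). Finally, write $L=L_1-L_2$, where
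\[
L_1=\log\frac{u(a,b')}{u(a,a')},\qquad L_2=\log\frac{u(a,b')}{u(b,b')}\ge0 .
\]
Both means are bounded by the first of the three quantities, and $\E e^{-L_1}\le1$. This proves (1).
\end{proof}

Write $\cO=\cO(I_0\cup I_1)$, and let $S_i$ be the total weight of $I_i$. The sets $I_0$ and $I_1$ are disjoint, so $T-S_0-S_1$ is a function of $\cO$. Let $\sigma$, $\sigma_0$ and $\sigma_1$ be the conditional standard deviations of $T$, $S_0$ and $S_1$ given $\cO$.

\begin{claim}\label{cl:spread}
$\sigma/\sigma_0\to0$ in probability.
\end{claim}

\begin{proof}
The conditional mutual information of $T$ and $S_0$ given $\cO$ is at most $h(I_0\cup I_1)-h(I_1)$, and similarly for $S_1$. By Claim~\ref{cl:scale}(2) and Pinsker's inequality, the total variation distance between the conditional law of $(T,S_i)$ and the product of its marginals tends to $0$ in probability. The marginals are log-concave, so after standardization their fourth moments are bounded. By the Cauchy--Schwarz inequality, the conditional correlations of $T$ with $S_0$ and with $S_1$ therefore tend to $0$ in probability. If $\varrho$ is the larger of their absolute values, then
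\[
\sigma^2=\operatorname{Cov}(T,S_0+S_1\,|\,\cO)\le\varrho\,\sigma(\sigma_0+\sigma_1)\le\varrho\,\sigma(2\sigma_0+\sigma).\qedhere
\]
\end{proof}

The edges of $I_0$ come before those of $I_1$ along $\gamma$. Let $k=|I_0|$, and let $P=(P_0,\dots,P_k)$ be the partial sums on $I_0$, so that $P_k=S_0$.

\begin{claim}\label{cl:lower}
Using $(\cO,P)$ and independent randomness, one can construct new partial sums $P'$, with $P'_0=0$, such that:
\begin{enumerate}
\item the law of $(\cO,P')$ is absolutely continuous with respect to that of $(\cO,P)$, and their total variation distance tends to $0$;
\item $0\le P_i-P_i'\le P_k-P_k'$ for all $i$;
\item $P_k-P_k'=10\sigma$ with probability tending to $1$.
\end{enumerate}
\end{claim}

\begin{proof}
Fix $\cO$, and regard $P_0$ in \eqref{eq:gibbs} as a variable too. Each factor is a log-concave function of the difference of two variables. So \eqref{eq:gibbs} is invariant under a common shift of the variables, and it is MTP$_2$, that is, it satisfies $p(x\vee x')p(x\wedge x')\ge p(x)p(x')$. Both properties persist when variables are integrated out \cite{KR}. In particular, for $0<i<k$, the conditional law of $P_i$ given $P_0,\dots,P_{i-1}$ and $P_k$ is stochastically increasing in these values.

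Given $P_0=\alpha$ and $P_k=\beta$, generate $P_1,\dots,P_{k-1}$ successively as conditional quantiles, using a vector $U$ of independent uniform variables. Call the result $\Xi(\alpha,\beta,U)$. It is nondecreasing in $\alpha$ and $\beta$, and commutes with a common shift of them. So for $\Delta=10\sigma$ we have, coordinatewise,
\[
\Xi(0,s-\Delta,U)\le\Xi(0,s,U)\le\Xi(\Delta,s,U)=\Xi(0,s-\Delta,U)+\Delta ,
\]
provided $s$ and $s-\Delta$ are interior to the support of the conditional density of $S_0$.

We may realize $P$ as $\Xi(0,S_0,U)$, with $U$ independent of $S_0$ given $\cO$. Put $P'=\Xi(0,S_0-\Delta,U)$ if $S_0-\Delta$ is interior to the support, and $P'=P$ otherwise. This gives (2) and absolute continuity. The conditional density of $S_0$ is unimodal and bounded by $1/\sigma_0$, so shifting it by $\Delta$ moves it by at most $\Delta/\sigma_0$ in total variation. The remaining assertions follow from Claim~\ref{cl:spread}.
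\end{proof}

The modification just constructed depends on the weights far from $I_0$, and we need to remove this dependence. Let $X$ consist of $\gamma^b$ and the weights of the edges of $\Lambda_{b'}$, and let $\phi$ consist of all the other weights. Let $E(X)$ be the set of values of $\phi$ for which the geodesic begins with $\gamma^b$. Given $X$, the law of $\phi$ is the product measure conditioned on $E(X)$, and the product measure of $E(X)$ is $u(b,b')$.

Let $\tilde\phi$ be a conditionally independent copy of $\phi$ given $X$, and let $\tilde\cO$ and $\tilde\sigma$ be the values of $\cO$ and $\sigma$ for $(X,\tilde\phi)$. Apply Claim~\ref{cl:lower} to the configuration $(X,\tilde\phi)$, and let $X'$ be obtained from $X$ by installing the new weights on $I_0$. Then $X'$ and $\phi$ are conditionally independent given $X$. Since $I_1$ contains no edge of $\Lambda_{b'}$, $X$ is a function of $(\tilde\cO,P)$. So the law of $X'$ is absolutely continuous with respect to that of $X$, and their total variation distance tends to $0$. Note that the event $G$ is determined by $X$.

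\begin{claim}\label{cl:same}
Almost surely on $G$, for almost every $\phi\in E(X)$, the weights of $(X,\phi)$ and those of $(X',\phi)$ give the same geodesic from $0$ to $y$. In particular, $E(X)\subseteq E(X')$ up to a null set.
\end{claim}

\begin{proof}
Let $\gamma$ be the geodesic for $(X,\phi)$. Ties have probability zero, so suppose that after the modification some detour is strictly faster than the corresponding segment of $\gamma$. The passage time of that segment must have increased. By Claim~\ref{cl:lower}(2), the weight of every initial or final part of $I_0$ has not increased. So the segment lies between the first and last edges of $I_0$, and hence within $\gamma^b\setminus\gamma^{a'}$.

The passage time of $\gamma^b\setminus\gamma^{a'}$ has not increased, and $\tau(\partial\Lambda_b,\partial\Lambda_{b'})$ has not changed. On $G$ the detour must therefore stay in $\Lambda_{b'}$. Then $\gamma^b$ is not optimal among paths in $\Lambda_{b'}$ for the weights of $X'$. This has probability zero, by absolute continuity.
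\end{proof}

The variable $L$ is a function of $X$. Let $L'$ be its value at $X'$. The modification does not affect $u(a,a')$, so $e^{L'-L}$ is the ratio of the measures of $E(X')$ and $E(X)$. By Claims~\ref{cl:same} and~\ref{cl:scale}(3), $L'\ge L$ with probability tending to $1$. On the other hand, $\E\arctan L'-\E\arctan L\to0$, because the laws of $X$ and $X'$ are close. Hence $\arctan L'-\arctan L\to0$ in probability. As $L$ is tight by Claim~\ref{cl:scale}(1), we get $L'-L\to0$ in probability.

Thus $E(X)$ fills almost all of $E(X')$, and the total variation distance between the product measures conditioned on these two sets tends to $0$ in probability. Given $(X,X')$, the variable $\phi$ has the first of these two laws. It follows that the total variation distance between the laws of $(X',\phi)$ and $(X,\phi)$ tends to $0$.

Now consider the event
\[
\mathcal B=\{T\le\E[T\,|\,\cO]-5\sigma\}.
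\]
By Chebyshev's inequality, it occurs for $(X,\phi)$ with probability at most $1/25$. With probability tending to $1$, the configuration $(X',\phi)$ has the same value of $\cO$ as $(X,\phi)$, and its value of $T$ is smaller by $10\tilde\sigma$. By exchangeability, $\tilde\sigma\ge\sigma$ with probability at least $1/2$. Also $T\le\E[T\,|\,\cO]+5\sigma$ with probability at least $24/25$. So $\mathcal B$ occurs for $(X',\phi)$ with probability at least $1/2-1/25-o(1)$. This contradiction proves Theorem~\ref{thm:power}.

\end{document}
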